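\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath, amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\PSL}{\textup{PSL}}
\newcommand{\SU}{\textup{SU}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\st}[1]{\mathsf{#1}}

\title{The Identity Problem for $2 \times 2$ Gaussian Integer Matrices \\ and for Rotations of the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\begin{document}
\maketitle

\begin{abstract}
The Identity Problem asks whether some nonempty product of given matrices is the identity matrix. It is decidable in $\SL(2,\Z)$ and undecidable in $\SL(4,\Z)$. We prove that it is already undecidable for $2 \times 2$ matrices of determinant one over the Gaussian integers. The same holds over the integers of every imaginary quadratic field, and in every non-uniform lattice of $\SL(2,\C)$. All generators but one may be fixed in advance. These groups contain no direct product of non-abelian free groups, so pairs of words cannot be encoded in them. We simulate a register machine instead, using the cusps of a fibred hyperbolic $3$-manifold. In the second part of the paper we show that the Group Problem and the Freeness Problem for semigroups are undecidable in the same groups. We then prove that no algorithm decides whether finitely many rotations of three-dimensional space, with entries in a fixed real number field, can be composed to give the identity. \\

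{\bf Keywords:} Identity Problem, Group Problem, Freeness, Matrix Semigroups, Bianchi Groups, Rotations, Undecidability.
\end{abstract}

\section{Introduction}

A finite set of matrices is a very simple model of computation, and much work has gone into finding the dimension at which questions about its products become undecidable. One of the most basic of these is the Identity Problem, which asks whether a finitely generated matrix semigroup contains the identity matrix. Closely related are the Group Problem, which asks whether the semigroup is a group, and the Freeness Problem, which asks whether factorizations over the generators are unique. See \cite{BCK04,Do23} for their history.

Bell and Potapov \cite{BP10} proved that the Identity and Group Problems are undecidable for $48$ matrices in $\SL(4,\Z)$. The number was later lowered to eight \cite{KNP18}. They drew the same conclusion for pairs of unit quaternions, that is, for rotations of the $3$-sphere. The Freeness Problem is undecidable for $3 \times 3$ integer matrices \cite{KBS91} and for $2 \times 2$ matrices over the quaternions \cite{BP08}. In the other direction, all three problems are decidable in $\SL(2,\Z)$ \cite{CK05,CN12}. The Identity Problem is also decidable for commuting matrices \cite{BB96}, in the special affine group of $\Z^2$ \cite{Do23a}, and in virtually solvable matrix groups over the algebraic numbers \cite{BD25}.

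The undecidability proofs above encode two independent words in one matrix. For the Identity Problem this is done with a direct product of two free groups. No such subgroup exists in $\SL(2,\C)$, where the centralizer of every non-central element is abelian. A recent breakthrough in dimension two is the proof by Quartz, Shevchenko, De Sterck and Liu \cite{QSDL26} that mortality is undecidable for $2 \times 2$ integer matrices. Their simulation uses determinants $\pm p$ and records errors in $p$-adic denominators. This is not available for integral matrices of determinant one.

In this paper we prove that the Identity, Group and Freeness Problems are undecidable in $\SL(2,\Z[i])$. More generally, they are undecidable in every \emph{non-uniform lattice} of $\SL(2,\C)$, that is, every discrete subgroup whose quotient is non-compact and of finite volume. This includes the Bianchi groups $\SL(2,\mathcal{O}_d)$, where $\mathcal{O}_d$ is the ring of integers of $\Q(\sqrt{-d})$, and the groups of all hyperbolic knots. The dimension cannot be lowered, and the ring cannot be replaced by $\Z$. Membership in finitely generated \emph{subgroups} of these lattices is decidable \cite{FW16}, so the difficulty belongs to semigroups alone. For related membership questions in $3$-manifold groups see \cite{FG25}.

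We also prove that the Identity and Group Problems are undecidable for rotations of the ordinary sphere with algebraic entries. Equivalently, they are undecidable for single unit quaternions, or for $2 \times 2$ unitary matrices. This lowers the dimension in the rotation theorem of \cite{BP10} from four to three. It is optimal, because rotations of the plane commute.

The proofs combine several known tools. We rely on the virtual fibring and virtual retraction theorems for hyperbolic $3$-manifolds \cite{Ag08,CDW12,Wi21}. Our ``edges'' are those of Agol's veering triangulation \cite{Ag11}, in the description by rectangles of Gu\'eritaud \cite{Gu16} and of Minsky and Taylor \cite{MT17}. The use of large angles at cone points is in the spirit of rotating families \cite{DGO17}. The arithmetic encoding of counters is due to Minsky \cite{Mi67} and Conway \cite{Co72}. Our markers for the states of an automaton play the role of the border letters of \cite{BP10} and of the free factors used by Lohrey and Steinberg \cite{LS10}.

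\section{The Identity Problem in Dimension Two}

{\bf Notation:} For a subset $X$ of a group, $\langle X \rangle$ is the semigroup of nonempty products of elements of $X$, and $X^*$ also includes the empty product. We write $1$ for the identity and $g^\Z$ for the cyclic group generated by $g$. Elements of a fixed finitely generated group are given as words in fixed generators.

An \emph{automaton} over a group has finitely many states, one initial state, one final state, and finitely many transitions $(\st a, \gamma, \st b)$ labelled by group elements $\gamma$. The \emph{value} of a path is the product of its labels. The automaton is \emph{trim} if every state lies on an accepting path. It is \emph{unambiguous} if distinct accepting paths have distinct values. In a trim unambiguous automaton, no nonempty closed path has value $1$.

\begin{prob}
Identity Problem - Given a finite subset $X$ of a group, decide whether $1 \in \langle X \rangle$.
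\end{prob}

The main idea is to store a register value $m$ as a power $t^m$ of a parabolic matrix. We take a second parabolic matrix $t'$ and a homomorphism $h$ to $\Q$ with $h(t) = \alpha h(t') \neq 0$. Then $t^{-m}t'^{\,m'}$ lies in $\ker h$ exactly when $m' = \alpha m$. When $h$ comes from a fibration, $\ker h$ is finitely generated, so a finite automaton can spell these elements, although it cannot count to $m$. The whole kernel contains far too many other elements to be useful. We therefore cut it down to elements which make no \emph{sharp turn} at any cusp, and we insert a sharp turn between consecutive steps of the computation. Sharp turns cannot cancel, and this forces each step to be honest. Much sharper turns will then force arbitrary products to follow the automaton.

We require the following results. Parts (i) and (ii) rest on Wise's work; see also \cite{AFW15}.

\begin{theorem}\label{topology}
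Let $M$ be an orientable non-compact hyperbolic $3$-manifold of finite volume.
\begin{itemize}
\item[(i)] \cite{Ag08,Wi21} Some finite cover of $M$ fibres over the circle.
\item[(ii)] \cite{CDW12,Wi21} Every geometrically finite subgroup of $\pi_1M$ is a retract of a subgroup of finite index.
\item[(iii)] \cite{Th86} If a class $\chi \in H^1(M;\Q)$ is induced by a fibration over the circle, then every rational class close enough to $\chi$ is a multiple of such a class. Its kernel in $\pi_1M$ is thus a finitely generated free group.
\end{itemize}
\end{theorem}

We shall reduce from a problem about one register. An \emph{affine machine} has finitely many states, two of which are called $\st{in}$ and $\st{out}$. It has finitely many instructions $I = (\st a, \st b, \alpha, \beta)$, where $\alpha$ is a positive rational and $\beta \in \Z$. This instruction takes the configuration $(\st a, m)$, with $m \in \Z$, to $(\st b, \alpha m + \beta)$, provided that $\alpha m \in \Z$.

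\begin{lemma}\label{machine}
For every integer $k \geq 1$ there is an affine machine, all of whose multipliers satisfy $|\alpha - 1| \leq 1/k$, for which the set
$$H = \{ n \geq 1 \mid \textrm{there is a run from } (\st{in}, kn) \textrm{ to } (\st{out}, 0) \}$$
is undecidable. For $n \in H$ there is such a run in which the register is never negative.
\end{lemma}
\begin{proof}
We perform arithmetic on $n$ while the register holds $kn$. Constants are added using $\alpha = 1$. To multiply $n$ by $c \in \{2,3\}$, apply the multipliers $(j+1)/j$ for $j = k, \ldots, ck-1$ in turn. To divide by $c$, apply their inverses in the opposite order. The first of these produces $(ck-1)n/c$, so the sequence can be executed exactly when $c$ divides $n$. To check that $c$ does not divide $n$, guess $r \in \{1, \ldots, c-1\}$, subtract $r$, divide by $c$, multiply by $c$, and add $r$.

These operations simulate a two-counter machine whose counters are the exponents of $2$ and $3$ in $n$. Choose one whose halting problem on the inputs $(a,0)$ is undecidable \cite{Mi67}. Let $\st{in} \neq \st{out}$ be its initial and halting states, and add a loop at $\st{out}$ which subtracts $1$ from $n$. The simulation of a halting computation never makes $n$ negative.
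\end{proof}

We now describe the geometry. Let $M$ be as in Theorem~\ref{topology}, and suppose that it fibres over the circle with fibre $S$. Put $G = \pi_1M$, and let $\chi : G \to \Z$ be the homomorphism with kernel $\pi_1S$. By Thurston's theorem the monodromy is pseudo-Anosov, with some dilatation $\lambda > 1$. We recall the standard picture; see \cite{FLP79,MT17}.

The surface $S$ has a flat metric with finitely many cone points, and with invariant horizontal and vertical foliations. Let $\Omega$ be the metric completion of its universal cover. This is a CAT(0) space, so geodesics in it are unique. The points added in the completion are the \emph{cusps}, and they have infinite cone angle. The other cone points have angle $j\pi$ with $j \geq 3$. Points of both kinds are called \emph{singular}. A \emph{saddle connection} is a geodesic segment which joins two singular points and contains no others. The following facts will be used.
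\begin{itemize}
\item $G$ acts on $\Omega$ by orientation-preserving affine maps, and $\pi_1S$ acts by deck transformations. An element $g$ multiplies horizontal lengths by $\lambda^{-\chi(g)}$ and vertical lengths by $\lambda^{\chi(g)}$.
\item No saddle connection is horizontal or vertical, and every infinite vertical half-leaf is dense in $S$. Modulo $\pi_1S$, there are finitely many saddle connections of length below any given bound.
\item The stabilizer of a cusp is a maximal parabolic subgroup, isomorphic to $\Z^2$. The stabilizer of any other singular point is infinite cyclic. In both cases $\chi$ is nonzero on it.
\end{itemize}
An element fixing two singular points is trivial. Indeed it fixes a saddle connection, so it lies in $\ker \chi$, and it is then a deck transformation with a fixed point.

The vertical \emph{rays} issuing from a singular point $z$ cut $\Omega$ into \emph{sectors} of angle $\pi$. Every other singular point lies inside one of them. We say that $z$ \emph{separates} $x$ from $y$ if these points lie in different sectors of $z$.

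\begin{definition}
Number the sectors of each cusp $z$ consecutively by $\Z$, following the orientation. For a singular point $x \neq z$, let $\sigma_z(x)$ be the number of its sector. The \emph{turn} of a pair $x,y$ at $z$ is
$$\angle_z(x,y) = \sigma_z(y) - \sigma_z(x).$$
For $x \neq y$, let $\nu(x,y)$ be the supremum of $|\angle_z(x,y)|$ over all cusps $z \neq x,y$. The pair is \emph{straight} if $\nu(x,y) \leq 1$.
\end{definition}

Turns are invariant under $G$. An element $g$ fixing a cusp shifts the numbers of its sectors by a constant, denoted by $\rot g$. This is a nonzero homomorphism on the stabilizer, since a loop around the puncture of $S$ shifts the sectors.

A \emph{chain} is a sequence $x_0, \ldots, x_l$ of singular points, with $l \geq 1$ and consecutive points distinct, in which each inner point $x_i$ separates $x_{i-1}$ from $x_{i+1}$. The next lemma says that chains behave like reduced paths in a tree.

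\begin{lemma}\label{chains}
Let $x_0, \ldots, x_l$ be a chain.
\begin{itemize}
\item[(i)] Its points are distinct. The points before $x_i$ all lie in one sector of $x_i$, and so do the points after $x_i$.
\item[(ii)] A singular point outside the chain separates at most one pair $x_{i-1}, x_i$.
\end{itemize}
Hence, for a cusp $z$, the turn $\angle_z(x_0,x_l)$ equals $\angle_z(x_{i-1},x_{i+1})$ if $z$ is an inner point $x_i$. If $z$ is outside the chain, it equals $\angle_z(x_{i-1},x_i)$ for some $i$.
\end{lemma}
\begin{proof}
We first observe that
\begin{equation}\label{tree}
\textrm{if $y$ separates $x$ from $z$, then $x$ and $y$ lie in the same sector of $z$.}
\end{equation}
The union of the rays of $z$ is connected and misses the rays of $y$, so it lies in one sector of $y$. The closure of the sector of $y$ containing $x$ therefore misses the rays of $z$. This closure is connected and contains $x$ and $y$, which proves (\ref{tree}).

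For (i), suppose that $x_0, \ldots, x_{i-1}$ lie in one sector of $x_i$. Then $x_i$ separates each of them from $x_{i+1}$. By (\ref{tree}), the points $x_0, \ldots, x_i$ lie in one sector of $x_{i+1}$. This induction and its mirror image prove (i).

For (ii), suppose that $z$ separates $x_{i-1}$ from $x_i$ and also $x_j$ from $x_{j+1}$, where $i \leq j$. By (\ref{tree}), $z$ lies in the backward sector of $x_i$ and in the forward sector of $x_j$. This is impossible if $i=j$. If $i<j$, then $x_j$ separates $z$ from $x_i$. So (\ref{tree}) puts $z$ in the forward sector of $x_i$, which is again impossible. The last assertion follows because turns at $z$ add up along the chain.
\end{proof}

\begin{lemma}\label{geodesics}
The ends of a saddle connection form a straight pair. The singular points on the geodesic between distinct singular points $x,y$ form a chain. In particular $\nu(x,y)$ is finite.
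\end{lemma}
\begin{proof}
Any two rays of $z$ form a geodesic through $z$. A convex set not containing $z$ therefore meets at most one of them, which gives the first claim. A saddle connection issuing from $z$ stays in one sector. Two directions in the same sector make an angle less than $\pi$, so a geodesic through $z$ changes sector there. This gives the second claim, and the third follows from Lemma~\ref{chains}.
\end{proof}

By a \emph{rectangle} we mean a Euclidean rectangle in $\Omega$, with horizontal and vertical sides, which has no singular point in its interior. An \emph{edge} is an ordered pair of singular points which are opposite corners of a rectangle. Its \emph{width} is the width of that rectangle. A \emph{gentle path} is a sequence $x_0, \ldots, x_l$, with $l \geq 1$, in which each $(x_{i-1},x_i)$ is an edge, and $x_{i-1}, x_{i+1}$ lie in adjacent sectors of each inner point $x_i$. It is a chain, and by the last two lemmas its ends form a straight pair.

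\begin{lemma}\label{edges}
\begin{itemize}
\item[(i)] $G$ acts freely on the edges, with finitely many orbits.
\item[(ii)] Every edge $(x,y)$ can be \emph{split}, upwards or downwards, into a gentle path $x,z,y$. There is a constant $\theta < 1$ such that each new edge has at most $\theta$ times the width of $(x,y)$. Splitting an edge of a gentle path gives a gentle path with the same initial and final sectors.
\item[(iii)] Some gentle path joins two distinct cusps.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a horizontal segment in $S$ of length at most $1/3$ which issues from a singular point. By minimality of the vertical foliation, there is an $L$ such that every vertical segment of length $L$ meets it. A rectangle of width at least $1$ thus has height at most $L$: otherwise its vertical midline would pass within $1/3$ of a singular point in its interior. Every rectangle has a translate under $G$ whose width is in $[1,\lambda)$. So all rectangles have area at most $\lambda L$, and every edge has a translate of bounded length. This proves (i).

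For (ii), slide the top (or the bottom) side of the rectangle outwards. By the area bound it meets a singular point $z$. Since no saddle connection is horizontal or vertical, $z$ is unique and is not a corner. The pairs $(x,z)$ and $(z,y)$ span rectangles inside the enlarged one. They leave $z$ on either side of one ray, so $x,z,y$ is a gentle path. The widths decrease, and the decrease is uniform by (i). By (\ref{tree}), $z$ lies in the same sector of $x$ as $y$, and in the same sector of $y$ as $x$. This proves the last claim of (ii).

For (iii), grow a square with a corner at a singular point until it meets another one. This produces an edge $(x,y)$. A vertical ray from a puncture is dense in $S$, and the rays of any one cusp other than $x,y$ cross the rectangle of $(x,y)$ at most once. So infinitely many cusps separate $x$ from $y$.

We claim that a cusp $z$ which separates the ends of an edge becomes a vertex after finitely many splittings. A ray of $z$ crosses the rectangle; let $J$ be its segment from $z$ to the rectangle. Split the edge by sliding along $J$ towards $z$. Either $z$ is the new vertex, or the ray crosses the rectangle of one of the two new edges, and we repeat with that edge. The widths tend to zero. If the process never stopped, the new vertices would be distinct singular points accumulating on the compact segment $J$, which is impossible. This proves the claim.

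Apply the claim to two cusps separating $x$ from $y$, one after the other. We get a gentle path through both, and we take the part between them.
\end{proof}

Fix a gentle path $\pi$ from a cusp $v$ to a cusp $v' \neq v$. We next pass to a subgroup in which these two cusps are homologically independent.

Let $\Gamma$ be a subgroup of finite index in $G$, and let $z$ be a singular point. An element of $\Gamma$ which fixes $z$ and one of its sectors fixes all its sectors. These elements form an infinite cyclic group on which $\chi$ is injective. Let $t_z$ be its generator with $\chi(t_z) > 0$, and put $t = t_v$ and $t' = t_{v'}$.

For $\Gamma = G$, the elements $t$ and $t'$ are parabolic with different fixed points. By Klein's combination theorem, suitable powers of them freely generate a geometrically finite subgroup. By Theorem~\ref{topology}(ii), some subgroup of finite index retracts onto it. Inside that subgroup, keep only the elements on which $\chi$ is divisible by a suitable integer. We obtain a subgroup $\Gamma$, fixed from now on, and a homomorphism $\eta : \Gamma \to \Q$ such that the corresponding elements $t,t'$ satisfy
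$$\chi(t) = \chi(t') = \eta(t), \qquad \eta(t') = 0.$$
For rational $\alpha$ put $h_\alpha = \chi + (\alpha-1)\eta$. Thus
$$h_\alpha(t) = \alpha\, h_\alpha(t'), \qquad h_\alpha(t') > 0.$$
Choose representatives for the finitely many $\Gamma$-orbits of edges. If $e$ is a representative and $\gamma \in \Gamma$, we call $h_\alpha(\gamma)$ the \emph{$\alpha$-level} of the edge $\gamma e$.

\begin{lemma}\label{levels}
There is an integer $k \geq 2$ such that, for every rational $\alpha$ with $|\alpha - 1| \leq 1/k$:
\begin{itemize}
\item[(i)] $\ker h_\alpha$ is a finitely generated free group;
\item[(ii)] $h_\alpha(t_z) > 0$ for every singular point $z$;
\item[(iii)] the $\alpha$-level changes by a bounded amount when an edge is split, and it tends to $+\infty$ along every infinite sequence of edges in which each is obtained by splitting the one before.
\end{itemize}
\end{lemma}
\begin{proof}
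Part (i) is Theorem~\ref{topology}(iii), applied to the cover of $M$ corresponding to $\Gamma$. Part (ii) holds for $\alpha$ near $1$ because there are finitely many orbits of singular points.

For (iii), write the edges of the sequence as $\gamma_ie_i$, with $e_i$ a representative. There are finitely many possibilities for $\gamma_i^{-1}\gamma_{i+1}$. So levels change by bounded amounts, and $|\eta(\gamma_i) - \eta(\gamma_0)| \leq c_1 i$ for a constant $c_1$. The widths decrease at least as fast as $\theta^i$. So $\chi(\gamma_i) - \chi(\gamma_0) \geq c_2 i - c_3$ for constants $c_2>0$ and $c_3$. It suffices to take $k > c_1/c_2$.
\end{proof}

Let $\mathcal{S}$ be the set of all $g \in \Gamma$ such that $gv' \neq v$, the pair $(v,gv')$ is straight, and
$$\angle_v(v', gv') = 0, \qquad \angle_{v'}(v, g^{-1}v) = 0.$$
The last two conditions say that the pair $(v,gv')$ starts in the same sector as $\pi$ and ends in the same sector as $g\pi$. Note that $1 \in \mathcal{S}$ and $t\mathcal{S} = \mathcal{S}$. The next lemma provides the multiplication gadget.

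\begin{lemma}\label{transport}
Let $\alpha$ be rational with $|\alpha-1| \leq 1/k$. There is an unambiguous automaton over $\Gamma$ whose set $R_\alpha$ of accepted values satisfies
$$\{ t^{-m}t'^{\,\alpha m} \mid m \in \Z, \ m \geq 0, \ \alpha m \in \Z \} \ \subseteq \ R_\alpha \ \subseteq \ \mathcal{S} \cap \ker h_\alpha .$$
\end{lemma}
\begin{proof}
Write $h = h_\alpha$, and say level for $\alpha$-level. Let $\ell$ be the largest level of an edge of $\pi$, and let $D$ bound the change of level in a splitting. Call an edge \emph{admissible} if its level lies in $[\ell, \ell+D]$. Since $h(\Gamma)$ is cyclic, the admissible edges form finitely many orbits under $\ker h$. Let $E$ be a set of representatives of these orbits.

The edges which leave a singular point $z$ in a given sector form finitely many orbits under $t_z^\Z$. By Lemma~\ref{levels}(ii), only finitely many of them are admissible.

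Take an automaton whose states are the elements of $E$, together with an initial and a final state. For $e,e' \in E$ and $\gamma \in \ker h$, include a transition labelled $\gamma$:
\begin{itemize}
\item from the initial state to $e$, if $\gamma e$ leaves $v$ in the sector containing $v'$;
\item from $e$ to $e'$, if $e$ followed by $\gamma e'$ is a gentle path;
\item from $e$ to the final state, if $e$ ends at $\gamma v'$ and arrives in the sector containing $\gamma v$.
\end{itemize}
We have just seen that there are finitely many transitions of the first two kinds. For each $e$ there is at most one of the third kind, since two such labels differ by an element of $t'^{\,\Z} \cap \ker h = \{1\}$.

Let $R_\alpha$ be the set of accepted values. Thus $g \in R_\alpha$ exactly when $g \in \ker h$ and there is a gentle path of admissible edges from $v$ to $gv'$, which starts in the sector containing $v'$ and ends in the sector containing $gv$. By Lemma~\ref{chains}, such a $g$ lies in $\mathcal{S}$.

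Now let $g = t^{-m}t'^{\,\alpha m}$ with $m \geq 0$, so that $h(g) = 0$. The gentle path $t^{-m}\pi$ runs from $v$ to $t^{-m}v' = gv'$. It starts and ends in the required sectors, because $t$ and $t'$ fix the sectors of $v$ and $v'$ respectively. All its edges have level at most $\ell$. Keep splitting edges of level less than $\ell$. By Lemma~\ref{levels}(iii) and K\"onig's lemma the process stops, and all edges are then admissible. Hence $g \in R_\alpha$.

Finally, $R_\alpha$ is a rational subset of the free group $\ker h$. By Benois' theorem \cite{Be69}, the reduced words representing its elements form a regular language. A deterministic automaton for this language gives an unambiguous automaton for $R_\alpha$, once its accepting states are joined to a new final state by transitions labelled $1$.
\end{proof}

Fix the machine of Lemma~\ref{machine} for this value of $k$. Choose $p' \in \Gamma$ fixing $v'$, with $\rot p' \geq 2$. For each instruction $I$ choose $p_I \in \Gamma$ fixing $v$, so that the numbers $\rot p_I$ are distinct and at least $2$. Put $u_I = p_Ip'$, and let $U$ be the set of these elements. An instruction $I = (\st a, \st b, \alpha, \beta)$ will be represented by the set
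$$p_I \cdot R_\alpha \cdot p' \cdot R_1^{-1} \cdot t^\beta.$$

Let us illustrate one correct step. Suppose that $m \geq 0$ and $\alpha m \in \Z$. Since $t$ commutes with $p_I$, and $t'$ with $p'$, we have
\begin{equation}\label{step}
t^m \cdot p_I \,(t^{-m}t'^{\,\alpha m})\, p' \,(t'^{\,-\alpha m}t^{\alpha m})\, t^\beta = u_I \cdot t^{\alpha m + \beta}.
\end{equation}
The register is updated, and the factor $u_I$ left behind does not depend on $m$. We must show that no other choices from $R_\alpha$ and $R_1$ can lead to a product of elements of $U$.

We also need a measure of how sharply a group element turns. For a cusp $z$ and $g \in \Gamma$, put $s_z(g) = \sigma_z(gv)$ if $gv \neq z$, and $s_z(g) = \sigma_z(gv')$ if $gv = z$. Define the \emph{size}
$$\|g\| = \sup_z |s_z(g) - s_z(1)|.$$
It is finite by Lemma~\ref{geodesics}. Invariance of turns gives $\sup_z|s_z(gg') - s_z(g)| = \|g'\|$. Hence
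$$\|gg'\| \leq \|g\| + \|g'\|, \qquad \|g^{-1}\| = \|g\|, \qquad \|t^m\| = 0.$$

\begin{definition}
A \emph{block} is an expression $B = q\,g\,p'\,g'^{-1}$, where $g,g' \in \mathcal{S}$, and where $q \in \Gamma$ fixes $v$ and has $\rot q \geq 2$.
\end{definition}

Each $u_I$ is a block. Multiplying a block on either side by a power of $t$ gives a block with the same value of $\rot q$, because $t\mathcal{S} = \mathcal{S}$. In particular, the elements representing instructions are blocks.

\begin{lemma}\label{blocks}
Let $W = B_1 \cdots B_l$ be a product of $l \geq 1$ blocks $B_i = q_ig_ip'g_i'^{-1}$.
\begin{itemize}
\item[(i)] $Wv \neq v$, and $\|W\| \leq \max(\rot p', \rot q_1, \ldots, \rot q_l)$.
\item[(ii)] If also $W = \tilde B_1 \cdots \tilde B_{l'}$ with blocks $\tilde B_i = \tilde q_i \tilde g_i p' \tilde g_i'^{-1}$, then $l' = l$ and
$$\rot q_1 = \rot \tilde q_1, \qquad q_1g_1 \in \tilde q_1 \tilde g_1\, t'^{\,\Z}, \qquad B_1 \in \tilde B_1\, t^\Z.$$
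\end{itemize}
\end{lemma}
\begin{proof}
Put $W_i = B_1 \cdots B_i$ and $W_0 = 1$, and define cusps
$$x_{2i} = W_iv, \qquad x_{2i-1} = W_{i-1}q_ig_iv' = W_ig_i'v'.$$
Consecutive pairs are translates of $(v,g_iv')$ or of $(g_i'v',v)$, so they are straight. By the definition of $\mathcal{S}$, the turns of the sequence at $x_{2i-1}$ and at an inner point $x_{2i}$ are
$$\angle_{v'}(g_i^{-1}v,\ p'g_i'^{-1}v) = \rot p', \qquad \angle_v(g_i'v',\ q_{i+1}g_{i+1}v') = \rot q_{i+1}.$$
So $x_0, \ldots, x_{2l}$ is a chain, and $Wv \neq v$. By Lemma~\ref{chains}, the turn $\angle_z(v,Wv)$ takes the displayed values at $x_1, \ldots, x_{2l-1}$. At every other cusp $z \neq v, Wv$ its absolute value is at most $1$. Moreover $s_z(W) - s_z(1)$ equals $\angle_v(v',x_1) = \rot q_1$ for $z = v$, and equals $\angle_v(g_l'v',v') = 0$ for $z = Wv$. This proves (i).

The points $x_1, \ldots, x_{2l-1}$ are exactly the cusps with $|\angle_z(v,Wv)| \geq 2$. Their order is determined too, since for distinct $i,j \geq 1$ the point $x_i$ separates $v$ from $x_j$ exactly when $i<j$. So the two factorizations in (ii) give the same chain. It follows that $l = l'$ and that $\rot q_1 = \angle_v(v',x_1) = \rot \tilde q_1$.

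The element $(\tilde q_1\tilde g_1)^{-1}q_1g_1$ fixes $v'$ and takes $g_1^{-1}v$ to $\tilde g_1^{-1}v$. These points lie in the same sector of $v'$, so this element is a power of $t'$. Likewise $\tilde B_1^{-1}B_1$ fixes $v$ and takes $g_1'v'$ to $\tilde g_1'v'$, so it is a power of $t$.
\end{proof}

\begin{lemma}\label{simulation}
There are a trim unambiguous automaton $\mathcal{A}$ over $\Gamma$, with initial state $\st{in}$ and final state $\st{out}$, and a constant $C_0$, such that:
\begin{itemize}
\item[(i)] the values of all paths of $\mathcal{A}$, and all elements of $U^*$, have size at most $C_0$;
\item[(ii)] distinct words over $U$, including the empty word, have distinct values;
\item[(iii)] for $n \geq 1$, we have $n \in H$ if and only if $t^{kn}w \in U^*$ for some value $w$ accepted by $\mathcal{A}$.
\end{itemize}
\end{lemma}
\begin{proof}
Replace each instruction $I = (\st a, \st b, \alpha, \beta)$ of the machine by an automaton from $\st a$ to $\st b$ for $p_IR_\alpha p'R_1^{-1}t^\beta$. Build it from private copies of the automata of Lemma~\ref{transport}, reversing the one for $R_1$. Then delete the states which lie on no accepting path. Every accepted value is a nonempty product of blocks, one for each instruction traversed.

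By Lemma~\ref{blocks}(i), accepted values and elements of $U^*$ have bounded size. Any path extends to an accepting path by a prefix and a suffix taken from a fixed finite list. This gives (i). Lemma~\ref{blocks} also shows that the value of a word over $U$ determines its length and its first letter, which gives (ii).

Suppose that two accepting paths have the same value. By Lemma~\ref{blocks}(ii), they traverse the same number of instructions and begin with the same instruction. Let their first blocks be $p_Igp'g'^{-1}t^\beta$ and $p_I\tilde gp'\tilde g'^{-1}t^\beta$. Then $\tilde g^{-1}g$ lies in $t'^{\,\Z} \cap \ker h_\alpha$, so $g = \tilde g$. Next, $\tilde g'g'^{-1}$ lies in $t^\Z \cap \ker \chi$, so $g' = \tilde g'$. The automata for $R_\alpha$ and $R_1$ are unambiguous, so the two paths agree during the first instruction. Cancel this block and continue. Hence $\mathcal{A}$ is unambiguous.

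If $n \in H$, apply (\ref{step}) along a run in which the register is never negative. This gives an accepted value $w$ with $t^{kn}w \in U^*$.

Conversely, suppose that
$$t^m B_1 \cdots B_l = u_{J_1} \cdots u_{J_{l'}},$$
where $m \in \Z$, the blocks $B_i$ represent instructions, and $B_1 = p_Igp'g'^{-1}t^\beta$. We have $l' \geq 1$ by Lemma~\ref{blocks}(i). Apply Lemma~\ref{blocks}(ii), with $t^mB_1$ as the first block. We obtain $l = l'$ and $I = J_1$, and also $g = t^{-m}t'^{\,a}$ for some $a \in \Z$. Since $h_\alpha(g) = 0$, we get $a = \alpha m$, so the instruction may be applied to $m$. Now
$$t^mB_1 = u_I\, t'^{\,a} g'^{-1} t^\beta \in u_I\, t^\Z,$$
so $g'^{-1} = t'^{\,-a}t^b$ for some $b \in \Z$. Since $\chi(g') = 0$, we get $b = a$. Thus $t^mB_1 = u_It^{\alpha m+\beta}$.

Cancel $u_I$ and continue. Starting from $m = kn$, the accepting path is seen to follow a run of the machine. At the end we are left with an equation $t^{m} = 1$, so the register finishes at $0$. This proves (iii).
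\end{proof}

The matrices in the Identity Problem may be multiplied in any order, so it remains to remove the automaton. We do this with markers which turn more sharply than anything the automaton can produce.

\begin{lemma}\label{markers}
For any $C \geq 0$ and $j \geq 1$ there are $\mu_1, \ldots, \mu_j \in \Gamma$, a cusp $z$ and a constant $C^*$ with the following property. Let
$$g = \mu_{i_0}^{\epsilon_0}\, w_1\, \mu_{i_1}^{\epsilon_1} \cdots w_l\, \mu_{i_l}^{\epsilon_l},$$
where $l \geq 0$, each exponent is $\pm 1$, and each $w_i$ has size at most $C$. Suppose that this word is \emph{reduced}, meaning that no factor $w_i = 1$ stands between two letters $\mu_a^{\epsilon}$ and $\mu_a^{-\epsilon}$. Then $gz \neq z$ and $\nu(z,gz) \leq C^*$. In particular $g \neq 1$.
\end{lemma}
\begin{proof}
Choose $q \in \Gamma$ fixing $v'$ with $\rot q > C+2$, and put $z = qv$. The pairs $(v,v')$ and $(v',z)$ are straight.

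We first show that an element $w \neq 1$ of size at most $C$ cannot fix $z$. Suppose that it does. Then $wv' \neq v'$, since $w$ cannot fix two singular points. The pair $(wv,wv')$ is straight, so $s_{v'}(w)$ is within $1$ of $\sigma_{v'}(wv')$; the two are equal if $wv = v'$. The pair $(wv',z) = w(v',z)$ is straight, so $\sigma_{v'}(wv')$ is within $1$ of $\sigma_{v'}(z)$. As $\sigma_{v'}(z) = s_{v'}(1) + \rot q$, we get $\|w\| \geq \rot q - 2 > C$, a contradiction.

Put $C_1 = C + 2\|q\|$. For $w \neq 1$ of size at most $C$, we have $wqv = wz \neq z$, and therefore
\begin{equation}\label{bounds}
|\sigma_z(wz) - s_z(1)| \leq \|wq\| \leq C_1, \qquad \nu(z,wz) \leq \|q^{-1}wq\| \leq C_1.
\end{equation}
Choose $r \in \Gamma$ fixing $z$ with $\rot r > 2C_1$, and put $\mu_i = r^i\, t\, r^i$.

Substitute these expressions into a reduced word, and merge powers of $r$ separated by a factor $1$. No merged exponent vanishes. We obtain
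$$g = r^{a_0}\, c_1\, r^{a_1} \cdots c_m\, r^{a_m},$$
where $m \geq 1$, $0 < |a_i| \leq 2j$, and each $c_i \neq 1$ has size at most $C$. Put $z_0 = z$ and $z_i = r^{a_0}c_1 \cdots r^{a_{i-1}}c_i\,z$, so that $z_m = gz$. Consecutive points are distinct. For $0<i<m$, the turn of the sequence at $z_i$ is
$$\angle_z(c_i^{-1}z,\ r^{a_i}c_{i+1}z) = a_i \rot r + \angle_z(c_i^{-1}z,\ c_{i+1}z).$$
By (\ref{bounds}), the last term has absolute value at most $2C_1$. So the turn is nonzero, and $z_0, \ldots, z_m$ is a chain. Lemma~\ref{chains} and (\ref{bounds}) now give the result, with $C^* = 2j\rot r + 2C_1$.
\end{proof}

\begin{theorem}\label{main}
The Identity Problem is undecidable in every non-uniform lattice $\Lambda$ of $\SL(2,\C)$. More precisely, there are a fixed finite set $X \subseteq \Lambda$ and a computable sequence $A_1, A_2, \ldots$ in $\Lambda$ for which no algorithm decides, given $n$, whether $1 \in \langle X \cup \{A_n\} \rangle$.
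\end{theorem}
\begin{proof}
By Selberg's lemma and Theorem~\ref{topology}(i), $\Lambda$ has a subgroup of finite index which is the fundamental group $G$ of a fibred manifold $M$ as above. We work in $\Gamma \subseteq G$.

Form an automaton $\mathcal{B}_n$ from $\mathcal{A}$ by adding a new initial state $\st s$, a new final state $\st o$, and the transitions
$$(\st s, t^{kn}, \st{in}), \qquad (\st{out}, 1, \st o), \qquad (\st o, u^{-1}, \st o) \quad (u \in U).$$
By Lemma~\ref{simulation}, it accepts the value $1$ exactly when $n \in H$. No nonempty closed path has value $1$, since such a path stays in $\mathcal{A}$ or at $\st o$. All values of paths have size at most $2C_0$, whatever $n$ is.

Apply Lemma~\ref{markers} with $C = 2C_0$. Take one marker $\mu_{\st a}$ for each state $\st a$, and one further marker $\mu$. Our generators are
$$\mu_{\st a}\, \gamma\, \mu_{\st b}^{-1} \quad \textrm{for each transition } (\st a, \gamma, \st b), \qquad \mu_{\st o}\, \mu\, \mu_{\st s}^{-1}, \qquad \mu_{\st o}\, \mu^{-1} \mu_{\st s}^{-1}.$$
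Only $A_n = \mu_{\st s}t^{kn}\mu_{\st{in}}^{-1}$ depends on $n$. Let $X$ consist of the others. The last two generators return to the initial state. The marker $\mu$ in them prevents two unsuccessful passes through the automaton from cancelling each other.

If $n \in H$, then the semigroup contains $\mu_{\st s}\mu_{\st o}^{-1}$. It therefore contains
$$(\mu_{\st s}\mu_{\st o}^{-1})(\mu_{\st o}\mu\mu_{\st s}^{-1})(\mu_{\st s}\mu_{\st o}^{-1})(\mu_{\st o}\mu^{-1}\mu_{\st s}^{-1}) = 1.$$

Suppose that $n \notin H$, and take any nonempty product $g$ of generators. Delete each pair $\mu_{\st b}^{-1}\mu_{\st b}$ which occurs where two generators meet. Between consecutive remaining markers there now stands either $1$ or the value of a path of $\mathcal{B}_n$. We claim that this word is reduced. The remaining junctions $\mu_{\st b}^{-1}\mu_{\st a}$ have $\st a \neq \st b$. Between consecutive markers $\mu_{\st a}$ and $\mu_{\st a}^{-1}$ stands the value of a nonempty closed path, which is not $1$. Between consecutive markers $\mu^{\pm 1}$ and $\mu^{\mp 1}$ stands an accepted value, which is not $1$ either. So Lemma~\ref{markers} applies, and
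\begin{equation}\label{nontrivial}
gz \neq z, \qquad \nu(z,gz) \leq C^*.
\end{equation}
In particular $g \neq 1$. Thus the identity is generated exactly when $n \in H$, and $H$ is undecidable.
\end{proof}

\section{Applications}

In this section we derive further undecidability results from Theorem~\ref{main} and its proof. We begin with the two companion problems for semigroups.

\begin{prob}
Group Problem - Given a finite subset $X$ of a group, decide whether $\langle X \rangle$ is a group.
\end{prob}

\begin{theorem}\label{group}
In every non-uniform lattice of $\SL(2,\C)$, the Group Problem is undecidable for a bounded number of generators.
\end{theorem}
\begin{proof}
We use the argument of \cite{BP10}. If a product equals $1$, then so do its cyclic permutations, and the generators occurring in it generate a group. Hence $1 \in \langle X \cup \{A_n\} \rangle$ exactly when some nonempty subset of $X \cup \{A_n\}$ generates a group. Now apply Theorem~\ref{main}.
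\end{proof}

\begin{prob}
Freeness Problem - Given a finite subset $X$ of a group, decide whether every element of $\langle X \rangle$ has only one factorization over $X$.
\end{prob}

\begin{theorem}\label{free}
In every non-uniform lattice of $\SL(2,\C)$, the Freeness Problem is undecidable. All generators but one may be fixed.
\end{theorem}
\begin{proof}
Form an automaton $\mathcal{C}_n$ from $\mathcal{A}$ by adding an initial state $\st s$, a state $\st o$, a final state $\st f$, and the transitions
$$(\st s, t^{kn}, \st{in}), \quad (\st{out}, 1, \st f), \quad (\st s, 1, \st o), \quad (\st o, 1, \st f), \quad (\st o, u, \st o) \ \ (u \in U).$$
It is trim. By Lemma~\ref{simulation}, it is unambiguous exactly when $n \notin H$. For every $n$, no nonempty closed path has value $1$, and all values of paths have size at most $C_0$. Take markers for the states from Lemma~\ref{markers}, with $C = 2C_0$. Take a generator $\mu_{\st a}\gamma\mu_{\st b}^{-1}$ for each transition $(\st a, \gamma, \st b)$.

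Cut a nonempty sequence of transitions into maximal paths. The corresponding product of generators becomes a reduced word
$$g = (\mu_{\st a_1}w_1\mu_{\st b_1}^{-1}) \cdots (\mu_{\st a_l}w_l\mu_{\st b_l}^{-1}),$$
where $w_i$ is the value of the $i$th path and $\st a_i, \st b_i$ are its ends. In particular $g \neq 1$.

We claim that $g$ determines the triples $(\st a_i, w_i, \st b_i)$. Suppose that a second such word $\tilde g$ has the same value, and let its last triple be $(\tilde{\st a}, \tilde w, \tilde{\st b})$. The word $g\tilde g^{-1}$ cannot be reduced, so $\st b_l = \tilde{\st b}$. Cancel these two markers. The resulting word contains the factor $w_l\tilde w^{-1}$, of size at most $2C_0$, and it cannot be reduced either. So $w_l = \tilde w$ and $\st a_l = \tilde{\st a}$. Remove the last path from both words and continue. Neither word runs out before the other, since nonempty products differ from $1$. This proves the claim. In particular, distinct transitions give distinct generators.

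If $n \in H$, two distinct accepting paths have the same value, and they give two factorizations of one matrix. Conversely, suppose that some matrix has two factorizations. By the claim, there are two distinct paths with the same ends and the same value. They extend to distinct accepting paths with the same value, so $n \in H$.
\end{proof}

The most familiar instances are the following. The last statement is the two-dimensional counterpart of the result on diagonal matrices in \cite{BP10}.

\begin{corollary}
Let $\mathcal{O}_d$ be the ring of integers of an imaginary quadratic field, for example $\Z[i]$. The Identity, Group and Freeness Problems are undecidable in $\SL(2,\mathcal{O}_d)$. It is also undecidable whether a finitely generated subsemigroup of $\SL(2,\mathcal{O}_d)$ contains a diagonal matrix.
\end{corollary}
\begin{proof}
The group $\SL(2,\mathcal{O}_d)$ is a non-uniform lattice, and words in fixed generators can be multiplied out to give explicit matrices. So Theorems~\ref{main}, \ref{group} and \ref{free} apply. The ring $\mathcal{O}_d$ has finitely many units, so diagonal matrices in this group have finite order. A subsemigroup therefore contains a diagonal matrix exactly when it contains the identity.
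\end{proof}

We turn to rotations. The bound on $\nu$ in (\ref{nontrivial}) has not been used so far. It allows us to replace the cusps by cone points of large finite angle, and the resulting group has a Galois conjugate which consists of rotations.

\begin{theorem}\label{rotations}
There is a real number field $K$ such that the Identity and Group Problems are undecidable for finite sets of rotations in $\SO(3,K)$. They are also undecidable for unit quaternions with coordinates in $K$, that is, in $\SU(2) \cap \SL(2,K(i))$. In each case the number of generators is bounded.
\end{theorem}
\begin{proof}
Let $M$ be the complement of the figure-eight knot. It fibres with a once-punctured torus as fibre, and
$$G = \langle a,b,\tau \mid \tau a \tau^{-1} = ab, \ \ \tau b \tau^{-1} = bab \rangle$$
is a presentation of its group. The loop around the puncture is $\partial = aba^{-1}b^{-1}$, and it commutes with $\tau$. Let $X$, $A_n$, $z$ and $C^*$ be as in the proof of Theorem~\ref{main}. For an integer $N \geq C^*+2$, let $Q_N$ be the normal closure of $\partial^N$ in $G$, and put $G_N = G/Q_N$.

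\medskip\noindent{\bf The reduction survives in $G_N$.} The group $Q_N$ lies in $\pi_1S$ and is the normal closure of $\partial^N$ there. The quotient $\Omega/Q_N$ is the universal cover of the torus orbifold with one cone point of order $N$. It is a complete, simply connected flat surface whose cone angles are all $2\pi N$, so it is CAT(0).

Let $n \notin H$ and $g \in \langle X \cup \{A_n\} \rangle$. By (\ref{nontrivial}) and Lemmas~\ref{chains} and \ref{geodesics}, the geodesic from $z$ to $gz$ is nontrivial, and at each cusp it passes through it makes an angle between $\pi$ and $(C^*+1)\pi$. Its image in $\Omega/Q_N$ therefore makes an angle of at least $\pi$ on both sides at every cone point. The image is a local geodesic in a CAT(0) space, so its ends are distinct. Hence $g \notin Q_N$. It follows that the images of $X \cup \{A_n\}$ generate the identity of $G_N$ exactly when $n \in H$.

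\medskip\noindent{\bf The group $G_N$ consists of rotations.} Fix $N$ so large that Thurston's hyperbolic Dehn filling theorem for orbifolds applies \cite{Th80,BoP01}. It gives an embedding of $G_N$ in $\PSL(2,\C)$. Since $H^2(G;\Z/2) = 0$ for a knot group, the resulting representation of $G$ lifts to $\rho : G \to \SL(2,\C)$.

Put $x = \tr\rho(a)$, $y = \tr\rho(b)$ and $\kappa = \tr\rho(\partial)$. The first relation gives $\tr\rho(ab) = x$. The second gives $y = \tr\rho(b \cdot ab) = xy - x$. So $x+y = xy$; call this number $u$. The commutator trace identity gives
$$\kappa = 2x^2 + y^2 - x^2y - 2 = u^2 - 3u - 2.$$
The image of $\partial$ in $\PSL(2,\C)$ is nontrivial and of finite order. So $\kappa$ is an algebraic integer whose conjugates all lie in $(-2,2)$. Hence $u$ is an algebraic integer whose conjugates all lie in $(-1,0) \cup (3,4)$. They cannot all lie in $(3,4)$, for then the norm of $u-3$ would be an integer strictly between $0$ and $1$. So some conjugate of $u$ lies in $(-1,0)$.

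As $\kappa \neq 2$, the pair $\rho(a), \rho(b)$ is irreducible. It is therefore determined up to conjugacy by the traces of $\rho(a)$, $\rho(b)$ and $\rho(ab)$, which are algebraic. So we may assume that its entries are algebraic. The relations determine $\rho(\tau)$ up to sign, and its entries are algebraic too. Apply a Galois automorphism which takes $u$ into $(-1,0)$, and keep the same notation. This does not change the kernel of the map to $\PSL(2,\C)$.

Now $x$ and $y$ are the roots of $T^2 - uT + u$. This polynomial is negative at $0$ and positive at $\pm 2$, so $x = 2\cos\phi$ and $y = 2\cos\psi$ with $\phi,\psi \in (0,\pi)$. We have
$$0 > \kappa - 2 = (x - 2\cos\phi\cos\psi)^2 - 4\sin^2\phi\,\sin^2\psi.$$
So $x = 2\cos\phi\cos\psi - 2\sin\phi\sin\psi\cos\delta$ for some real $\delta$. The unit quaternions
$$\cos\phi + \mathbf{i}\sin\phi, \qquad \cos\psi + (\mathbf{i}\cos\delta + \mathbf{j}\sin\delta)\sin\psi$$
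have algebraic coordinates. Their traces are $x$ and $y$, and their product has trace $x$. After a conjugation over the algebraic numbers, we may take them to be $\rho(a)$ and $\rho(b)$.

The matrix $P = \rho(\tau)$ conjugates these two unitary matrices to unitary matrices, so $P^*P$ commutes with both. By irreducibility $P^*P$ is scalar. It is positive definite of determinant $1$, so $P$ is unitary. Thus $\rho(G)$ consists of unit quaternions with coordinates in a real number field $K$, and $G_N$ embeds in $\SO(3,K)$.

\medskip
The Identity Problem is therefore undecidable in $\SO(3,K)$. A semigroup of unit quaternions acts with a trivial rotation among its elements exactly when it contains $1$ or $-1$, and in either case it contains $1$. So the problem is undecidable for unit quaternions as well. The Group Problem follows as in Theorem~\ref{group}.
\end{proof}

\section{Conclusion}

We have shown that the Identity, Group and Freeness Problems, which are all decidable for $2 \times 2$ matrices of determinant one over $\Z$, become undecidable over $\Z[i]$ and in every non-uniform lattice of $\SL(2,\C)$. We have also shown that the Identity and Group Problems are undecidable for rotations of three-dimensional space. In both cases the dimension is the least possible.

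The number of generators in our reductions is fixed, but we have not computed it, and it is certainly large. The groups $G_N$ in the proof of Theorem~\ref{rotations} are uniform lattices of $\PSL(2,\C)$, but our argument needs a singular point with many sectors and does not cover all uniform lattices. It also does not address $\SL(3,\Z)$ or rotations with rational entries.

\end{document}
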